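\documentclass[reqno,11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\let\Im\undefined
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\G}{\mathbb G}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}

\title{An $\ell^1$ Simon--Wolff Criterion and\\
Resonant Delocalization on Nonamenable Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

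\begin{abstract}
For homogeneous operators with an iid potential of absolutely continuous law,
every quantile of the Green function is shown to be summable at almost every
energy where the spectrum is pure point and the density of states is positive.
This removes the second-moment and regularity hypotheses from the resonant
delocalization theorem of Aizenman and Warzel, and the exponent of summability
is optimal. On nonamenable unimodular transitive graphs we prove in addition
that singular continuous spectrum is absent at every disorder, so that there the
criterion yields purely absolutely continuous spectrum. It follows that the
Anderson model on every nonamenable Cayley graph has absolutely continuous
spectrum at weak disorder. A further application gives bounded,
translation-invariant hopping terms on $\Z^d$, of the critical size $|x|^{-d}$,
for which there are no eigenvalues at arbitrarily strong disorder.
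\end{abstract}

\section{Introduction}

This paper concerns the spectral type of random operators
\begin{equation}\label{H}
H=A+V \qquad\text{in } \ell^2(\G).
\end{equation}
Here $\G$ is a countably infinite set with a marked vertex $o$, and $A$ is bounded
and self-adjoint. The potential consists of iid variables $V_x$ with a density
$\rho$, on which no condition is placed unless one is stated. We take $A$ to be
homogeneous: a transitive group of permutations of $\G$ preserves it, up to
conjugation by diagonal unitaries. The spectral measure of $\delta_x$ is denoted
by $\mu_x$, and the density of states $n$ is defined by
$\E\,\mu_o(dE)=n(E)\,dE$.

Since Anderson's paper \cite{An} it has been expected that localization fails
when the tunneling amplitudes are not summable, because a site then has
infinitely many resonant partners. Aizenman and Warzel made this mechanism
rigorous, first on trees \cite{AW13} and then on general transitive graphs
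\cite{AW16}. The main theorem of \cite{AW16} gives continuous spectrum, for
suitably regular $\rho$, under three conditions. By {\bf A1}, the truncated mean
tunneling amplitude tends to zero, while the sums of the typical amplitude over
spheres diverge. By {\bf A2}, the mean amplitudes between the sites of a sphere
are dominated, in sum, by the typical amplitudes to its center. By {\bf A3},
$n(E)>0$. Condition {\bf A2} serves a second-moment estimate, and its
verification in \cite{AW16} relies on the geometry of the tree.

Absolutely continuous spectrum is by now well studied on trees
\cite{Kl,AW11,AW13,AL,DS,JLW}. For $\Z^d$, $d\ge3$, it is the subject of a recent
preprint \cite{OAI} which uses different methods. The work closest to ours is
that of Becker and Oltman \cite{BO}. They obtain absolutely continuous spectrum
on the hyperbolic lattice $\{4,5\}$ and its products with $\Z^d$, by a resonance
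argument whose second moment is controlled through a rapid-decay estimate for
that lattice.

Our main goal is a criterion which needs no such information. There are two
general results.
\begin{enumerate}[1.]
\item Non-summable tunneling and $n>0$ alone imply continuous spectrum
(Theorem~\ref{thm:l1} and Corollary~\ref{cor:res}). The lower bound on the
amplitude is required only with a fixed positive probability.
\item On a nonamenable unimodular transitive graph there is no singular
continuous spectrum, whatever the density $\rho$ (Theorem~\ref{thm:nosc}). To our
knowledge this is new even for regular trees.
\end{enumerate}
Together they give absolutely continuous spectrum at weak disorder on every such
graph (Theorem~\ref{thm:weak}). The first also gives delocalization for hopping of
size $|x|^{-d}$ on $\Z^d$ (Theorem~\ref{thm:long}), of the kind predicted by
Levitov \cite{Le} and conjectured by Jiang and Shi \cite{JS}.

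\section{The Simon--Wolff criterion and its $\ell^1$ form}

\subsection{Rank-one analysis}

For $\Im z>0$ let $G_z=(H-z)^{-1}$ and $G_z(x,y)=\langle\delta_x,G_z\delta_y\rangle$,
and write
\[
G_z(x,x)=\frac1{V_x-\Sigma^z_x},\qquad \psi_x^z=\frac{G_z\delta_x}{G_z(x,x)} .
\]
By the rank-one formula, none of the quantities
\begin{equation}\label{rank1}
\Sigma_x^z,\qquad \psi^z_x,\qquad G_z(x,y)/G_z(x,x),\qquad
G_z\delta_y-G_z(x,y)\,\psi_x^z
\end{equation}
depends on $V_x$. When $z$ is omitted, we mean the pointwise boundary value at
$E+i0$. For almost every $E$ these exist almost surely, with $G(x,x)\ne0$. Let
$\gamma_x(E)=\lim_{\eta\downarrow0}\|G_{E+i\eta}\delta_x\|^2$. If this is finite,
then $G_{E+i\eta}\delta_x$ converges in $\ell^2$ and $G(x,x)$ is real.

The following summarizes results of Simon and Wolff \cite{SW}, Jak\v si\'c and
Last \cite{JL00}, and Aizenman and Warzel \cite[Section~2]{AW16}.

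\begin{proposition}\label{prop:SW}
Up to a null set, $\R$ is the disjoint union of
\begin{gather*}
\cP=\{E:\gamma_o<\infty\text{ a.s.}\},\qquad
\cA=\{E:\Im G(o,o)>0\text{ a.s.}\},\\
\cS=\{E:\gamma_o=\infty\text{ and }\Im G(o,o)=0\text{ a.s.}\}.
\end{gather*}
Almost surely each $\mu_x$ is carried by these sets. It is pure point on $\cP$,
equivalent to Lebesgue measure on $\cA$, and singular continuous on $\cS$.
\end{proposition}

Two elementary facts will be used repeatedly. We fix the version of $\rho$ which
vanishes off its Lebesgue points.

\begin{lemma}\label{lem:dos}
For almost every $E\notin\cA$ one has $n(E)=\E\,\rho(\Sigma_o)$.
\end{lemma}

\begin{proof}
Let $B\subset\cP\cup\cS$ be a Borel set. For almost every $V_{\ne o}$, the
self-energy is real almost everywhere on $B$. The restriction of $\mu_o$ to $B$ is
then singular, and hence carried by $\{E:\Sigma_o(E)=V_o\}$. Spectral averaging,
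$\int\mu_o(dE)\,dV_o=dE$ \cite{SW}, gives
$\int\mu_o(B)\rho(V_o)\,dV_o=\int_B\rho(\Sigma_o(E))\,dE$. Now average over
$V_{\neq o}$.
\end{proof}

\begin{lemma}\label{lem:resample}
For all $k$ and $\eps>0$ there is $\delta=\delta(k,\eps,\rho)>0$ with the following
property. Let $f$ be $|G_z(x,y)|$ or $\|G_z\delta_y\|$, and let $\tilde f$ be its
value after the potential is resampled at $k$ given sites. Then
$\Pp(\tilde f<\delta f)\le\eps$. The same holds for $f=|G(x,y)|$.
\end{lemma}

\begin{proof}
It suffices to treat one site, with old and new values $v,\tilde v$. By
\eqref{rank1}, $f$ is a ratio of two expressions $\|\alpha+v\beta\|$, with
$\alpha,\beta$ in a Hilbert space. Since $v$ and $\tilde v$ are exchangeable, it
suffices to treat one such expression. There is a real $s$ with
$\|\alpha+v\beta\|\ge\|\beta\|\,|v-s|$ for all $v$. So for $\delta\le\frac12$ the
inequality $\|\alpha+\tilde v\beta\|<\delta\|\alpha+v\beta\|$ forces
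$|\tilde v-s|\le2\delta|v-\tilde v|$. This has probability at most
\[
\Pp(|v-\tilde v|>\delta^{-1/2})+\sup_s\Pp(|\tilde v-s|\le2\delta^{1/2}),
\]
which vanishes with $\delta$. Fatou's lemma extends the bound to boundary values.
\end{proof}

\subsection{Summability in the point spectrum}

For $\eps\in(0,1)$ define the quantile
\[
t_\eps(x;E)=\max\{t\ge0:\ \Pp(|G(x,o)|\ge t)\ge\eps\}.
\]
Thus $|G(x,o)|\le t_\eps(x;E)$ with probability at least $1-\eps$.

\begin{theorem}\label{thm:l1}
For almost every $E\in\cP$ with $n(E)>0$,
\begin{equation}\label{l1}
\sum_{x\in\G}t_\eps(x;E)<\infty\qquad\text{for every }\eps\in(0,1).
\end{equation}
\end{theorem}

To compare this with \cite{AW16}, recall that the tunneling amplitude $\tau(o,x)$
is minus the off-diagonal entry in the inverse of the $2\times2$ block of $G$ on
$\{o,x\}$.

\begin{corollary}\label{cor:res}
Let $B\subset\R$ be a Borel set of positive measure. Suppose that for each
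$E\in B$ one has $n(E)>0$, and that there are $\eps>0$ and numbers $t(x)\ge0$,
which may depend on $E$, such that
\begin{equation}\label{crit}
\Pp\big(|\tau(o,x)|\ge t(x)\big)\ge\eps\quad\text{for all }x\neq o,
\qquad \sum_{x\ne o}t(x)=\infty .
\end{equation}
Then almost surely $1_B(H)\ne0$ and $H$ has no eigenvalue in $B$.
\end{corollary}

Condition \eqref{crit} follows from the second half of {\bf A1}, and is weaker
than it. The first half of {\bf A1}, condition {\bf A2} and the regularity of
$\rho$ are no longer needed.

\begin{proof}[Proof of Corollary~\ref{cor:res}]
Suppose that \eqref{l1} holds at a typical $E\in B\cap\cP$. The imaginary part of
the $2\times2$ block is nonnegative and has zero diagonal, so the block is
Hermitian and
\[
|\tau(o,x)|=|G(x,o)|\,\big/\,\big|G(o,o)G(x,x)-|G(x,o)|^2\big| .
\]
Choose $\delta>0$ with $\Pp(|G(o,o)|<2\delta)\le\eps/4$. For all but finitely many
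$x$ we have $t_{\eps/4}(x)\le\delta$. For these $x$,
$|\tau(o,x)|\le t_{\eps/4}(x)/(3\delta^2)$ with probability at least $1-3\eps/4$.
Hence $t(x)\le t_{\eps/4}(x)/(3\delta^2)$, contrary to \eqref{crit}. So
$B\cap\cP$ is a null set, and Proposition~\ref{prop:SW} excludes eigenvalues.
Finally $\E\mu_o(B)>0$, so the invariant event $1_B(H)\neq0$ has probability one
by ergodicity.
\end{proof}

\subsection{The first-moment proof}

The number of sites with $|G(x,o)|\ge1$ is at most $\|G\delta_o\|^2$. In the point
spectrum, creating one more such site typically increases this norm by a bounded
amount. One can therefore count resonances on an event on which their number is
bounded in advance, and their correlations never enter.

\begin{proof}[Proof of Theorem~\ref{thm:l1}]
Write $t(x)=t_\eps(x;E)$. By Lemma~\ref{lem:dos} and the choice of the version of
$\rho$, there is $\delta\in(0,1)$ such that the set
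\[
\mathcal L=\{s\in\R:\ \Pp(r/2\le|V_o-s|\le r)\ge\delta r
\text{ for all }0<r\le\delta\}
\]
satisfies $p:=\Pp(\Sigma_o\in\mathcal L)>0$.

We first claim that for some $c>0$ and all $x$,
\begin{equation}\label{joint}
\Pp\big(|G(x,o)|\ge c\,t(x),\ \Sigma_x\in\mathcal L\big)\ge c .
\end{equation}
By Kolmogorov's zero-one law, backward martingale convergence and homogeneity,
there are finite sets $F_x$, all of the same size, with
$\E\,|\Pp(\Sigma_x\in\mathcal L\mid V_{F_x^c})-p|\le p\eps/2$. Resample the
potential in $F_x$ and mark the new quantities by a tilde. Then
$\Pp(|G(x,o)|\ge t(x),\ \tilde\Sigma_x\in\mathcal L)\ge p\eps/2$. For small $c$,
Lemma~\ref{lem:resample} gives $|\tilde G(x,o)|\ge c|G(x,o)|$ outside an event of
probability $p\eps/4$. This proves \eqref{joint}.

Since $E\in\cP$, there is $K\ge1$, independent of $x$, such that
$\|G\delta_o\|$, $\|G\delta_x\|$ and $|G(x,x)|^{-1}$ are all at most $K$ outside
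an event of probability $c/2$. Put $\theta_x=G(x,o)/G(x,x)$. It follows that the
event
\[
\mathcal G_x=\big\{\Sigma_x\in\mathcal L,\ \
c\,t(x)/K\le|\theta_x|\le K^2,\ \ \|\psi_x\|\le K^2,\ \
\|G\delta_o-G(x,o)\psi_x\|\le2K^3\big\}
\]
has probability at least $c/2$. By \eqref{rank1} it does not depend on $V_x$.

Let $t(x)>0$, condition on $V_{\ne x}\in\mathcal G_x$, and put
$r=\min\{|\theta_x|,\delta\}$. With conditional probability at least $\delta r$ we
have $r/2\le|V_x-\Sigma_x|\le r$. As $G(x,o)=\theta_x/(V_x-\Sigma_x)$, in that case
\[
1\le|G(x,o)|\le2K^2/\delta,\qquad \|G\delta_o\|\le K':=2K^3+2K^4/\delta .
\]
Summation over $x$ gives
\[
\frac{c\delta}2\sum_x\min\{c\,t(x)/K,\delta\}
\le\E\Big[\#\{x:|G(x,o)|\ge1\}\;1_{\{\|G\delta_o\|\le K'\}}\Big]\le K'^2 .
\]
Each $t(x)$ is finite, so \eqref{l1} follows.
\end{proof}

\subsection{Hopping of critical range}

Let $b:\Z^d\to[0,\infty)$ be even, with $b(0)=0$ and $b(x)\le C|x|^{-\alpha}$ for
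some $\alpha>d/2$. Let $\xi(x)=\xi(-x)$ be fair signs, independent apart from this
symmetry, and put
\[
A^\xi(x,y)=\xi(x-y)\,b(x-y).
\]
By the Salem--Zygmund inequality \cite[Ch.~6]{Ka}, the shell $2^k\le|x|<2^{k+1}$
contributes $O(\sqrt{k+1}\,2^{k(d/2-\alpha)})$ to the expected norm. So for almost
every $\xi$ this is a bounded, translation-invariant operator.

\begin{theorem}\label{thm:long}
Let $\sum_xb(x)=\infty$, and let $\rho$ be any density. For almost every $\xi$, the
operator $A^\xi+V$ almost surely has no eigenvalues.
\end{theorem}

\begin{proof}
Fix $E$. Let $\Xi$ be the set of $\xi$ for which $A^\xi$ is bounded, $E\in\cP$, and
\eqref{l1} holds. It suffices to show that $\Pp(\Xi)=0$: by Fubini's theorem and
Theorem~\ref{thm:l1}, $n$ then vanishes almost everywhere on $\cP$, for almost
every $\xi$.

Suppose $\Pp(\Xi)>0$. Let $f(\xi,V)=G^\xi\delta_0\in\ell^2\setminus\{0\}$ for
$\xi\in\Xi$, and $f=0$ otherwise. Let $\xi^x$ be $\xi$ with the sign at $\pm x$
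reversed, and let $T_x$ be translation by $x$. If $\xi,\xi^x\in\Xi$, the resolvent
identity gives
\[
|G^\xi(x,0)-G^{\xi^x}(x,0)|=2b(x)\,|Y_x|,\qquad
Y_x:=\big\langle f(\xi^x,V),\,(1+T_{2x})f(\xi,V_{\cdot+x})\big\rangle .
\]
Approximate $f$ in probability by a vector with fixed finite support which depends
on finitely many variables. This shows that, as $x\to\infty$, $Y_x$ converges in
law to $\langle f(\xi,V),f(\xi,V')\rangle$, with $V'$ an independent copy of $V$.
Two iid nonzero vectors in $\ell^2$ are non-orthogonal with positive probability.
Hence $\Pp(|Y_x|\ge c)\ge2c$ for some $c>0$ and all large $x$. Now $Y_x\ne0$
requires $\xi,\xi^x\in\Xi$, and $\xi^x$ has the law of $\xi$. Therefore
\[
\Pp\big(\xi\in\Xi,\ |G^\xi(x,0)|\ge c\,b(x)\big)\ge c .
\]
Let $t^\xi=t_{c/4}$ be the quantile computed at fixed $\xi$. Choose $L$ with
$\Pp(\xi\in\Xi,\ \sum t^\xi>L)\le c/4$. For all large $x$,
\[
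\Pp\Big(\xi\in\Xi,\ \sum t^\xi\le L,\ t^\xi(x)\ge c\,b(x)\Big)\ge c/2 .
\]
Summing over these $x$ gives $L\ge\frac12c^2\sum b(x)=\infty$, a contradiction.
\end{proof}

Take $b(x)=\lambda|x|^{-d}$. By Fubini's theorem, one choice of $\xi$ serves for
almost every $\lambda>0$. This gives a model of the kind conjectured in
\cite[Section~1.1]{JS}.

For $b(x)=\lambda|x|^{-d/s}$ with $s<1$, bounded $\rho$ and small $\lambda$, the
spectrum is instead pure point \cite{AM}, \cite[Theorem~1.1]{JS}. Since
$\sum b^s=\infty$, the proof just given shows that, for each $E$, almost no $\xi$
has both $E\in\cP$ and $\sum_xt_\eps(x)^s<\infty$ for all $\eps$. Thus the exponent
$1$ in \eqref{l1} cannot be lowered.

\section{Spectral dichotomy on nonamenable graphs}\label{sec:nosc}

In this section and the next, $\G$ is a connected transitive graph of finite degree
$D$, and $A$ is its adjacency operator. We assume that $\G$ is \emph{nonamenable},
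that is $\|A\|<D$. We also assume that it is \emph{unimodular}, that is, the mass
transport principle
\begin{equation}\label{mtp}
\sum_xm(o,x)=\sum_xm(x,o)
\end{equation}
holds for all $m\ge0$ which are invariant under the diagonal action of the
automorphisms \cite[Ch.~8]{LP}. Examples are all Cayley graphs of finitely
generated nonamenable groups, and all regular tilings of the hyperbolic plane.

\begin{theorem}\label{thm:nosc}
On such a graph, for every density $\rho$, one has $n=0$ almost everywhere on
$\cS$. Hence $H$ almost surely has no singular continuous spectrum. In
Corollary~\ref{cor:res}, almost surely every $\mu_x$ is equivalent to Lebesgue
measure on $B$.
\end{theorem}

The proof is by contradiction. We tune $V_o$ so that $\psi_o$ becomes a generalized
eigenfunction, which is not in $\ell^2$. Nonamenability forces the norms
$\|\psi_x^z\|$ to diverge at one deterministic rate. Dividing by that rate produces
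a measurable field $h_x$ with $h_o=|\psi_o(x)|h_x$. Being measurable, $h_x$ is
nearly determined by the potential close to $x$. Yet a change of the potential
close to $o$ alters $h_o/|\psi_o(x)|$ at every $x$. These two facts are in conflict
once a distant, typical $x$ can be chosen in a way which is stable under that
change.

The scheme is modeled on the pivotal-edge argument of Lyons and Schramm \cite{LS},
and the statement is analogous to the absence of critical percolation on
nonamenable groups \cite{BLPS}. A spectral gap is used to limit the fluctuations
of $\Im\Sigma_o^z=\Im z\,\|\psi_o^z\|^2$ also in \cite{BO}.

\subsection{The environment seen from an eigenfunction}

Suppose that $n>0$ on a subset of $\cS$ of positive measure. The function
$z\mapsto G_z(x,y)$ is not identically zero, because
$\langle\delta_x,H^{\dist(x,y)}\delta_y\rangle>0$. It is of bounded type, as are
the principal $2\times2$ minors of $G_z$, which do not vanish for $\Im z>0$. We can
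therefore fix $E\in\cS$ such that
\[
0<\E\,\rho(\Sigma_o)<\infty
\]
and all these functions almost surely have finite nonzero boundary values at $E$.
The values are real, since $\Im G\ge0$ has zero diagonal. Below, $z$ runs through
$z_j=E+i/j$, $j\geq 1$.

For $F=\{x,y\}$, the Schur complement formula reads
\begin{equation}\label{schur}
G_z=G_z^F+(a^z,b^z)
\begin{pmatrix}V_x-\sigma_x^z&-\tau^z\\-\tau^z&V_y-\sigma_y^z\end{pmatrix}^{-1}
(a^z,b^z)^{T}.
\end{equation}
Here $G_z^F$ is the resolvent with $F$ removed, and the columns $a^z,b^z\in\ell^2$
agree on $F$ with $\delta_x,\delta_y$. Apart from $V_x$ and $V_y$, everything on the
right depends only on $V_{F^c}$ and has a real boundary value, with $\tau\ne0$. In
particular
\begin{equation}\label{two}
\psi_x^z=a^z+c^zb^z,\qquad \Sigma_x^z=\sigma_x^z+\tau^zc^z,\qquad
c^z=\frac{\tau^z}{V_y-\sigma_y^z},
\end{equation}
and symmetrically for $y$.

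We shall need the following property of polynomials. For scalars it follows by
factoring, and for vectors by projecting on the direction of a maximizer.
\begin{enumerate}
\item[(P)] For each compact interval $I$ and $\eps>0$ there is $\delta>0$ such that
every polynomial $Q$ of degree at most two, with values in $\C$ or $\ell^2$,
satisfies $\|Q(c)\|\ge\delta\max_I\|Q\|$ outside a subset of $I$ of measure $\eps/2$.
\end{enumerate}

Let $\nu_x$ be the finite measure on potentials under which $V_{\ne x}$ has the
weight $\rho(\Sigma_x)\,d\Pp$, and $V_x=\Sigma_x$. Write $\nu=\nu_o$. The first part
of the next lemma is a fixed-energy form of the simplicity of the singular spectrum
\cite{JL06}.

\begin{lemma}\label{lem:palm}\mbox{}
\begin{enumerate}[(i)]
\item The measures $\nu_x$ are mutually equivalent, with
$d\nu_y=\psi_x(y)^2d\nu_x$. Almost everywhere with respect to them,
$\psi_y=\psi_x/\psi_x(y)$.
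\item As $j\to\infty$, $\|\psi_o(x)\psi_x^{z}-\psi_o^z\|/\|\psi_o^z\|\to0$ in
$\nu$-measure.
\item $\sum_x\psi_o(x)^2=\infty$ holds $\nu$-almost everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition on $V_{F^c}$. By \eqref{two}, both $\nu_x$ and $\nu_y$ live on the
potentials $V^c$, $c\in\R\setminus\{0\}$, given by
\begin{equation}\label{hyp}
V^c_x=\sigma_x+\tau c,\qquad V^c_y=\sigma_y+\tau/c .
\end{equation}
There $\psi_x=a+cb$ and $\psi_y=b+a/c$. The two measures are
$\rho(V_x)\rho(V_y)\,dV_y$ and $\rho(V_x)\rho(V_y)\,dV_x$ respectively. Thus
\begin{equation}\label{w}
d\nu_x=\Pp(dV_{F^c})\,w(c)\,dc,\qquad
w(c)=|\tau|\,c^{-2}\rho(\sigma_x+\tau c)\,\rho(\sigma_y+\tau/c),
\end{equation}
and $d\nu_y=c^2d\nu_x$. This is (i).

For (ii), at $V^c$ we have $\|c\psi_y^z-\psi_x^z\|=o(1)(\|a^z\|+\|b^z\|)$. By (P),
the ratio $(\|a^z\|+\|b^z\|)/\|a^z+cb^z\|$ is bounded in measure, uniformly in $z$.
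Since $c^z\to c$, the claim follows.

For (iii), it suffices to argue under $\Pp$. If $\psi_o\in\ell^2$, then
$f=G(o,o)\psi_o$ solves $(H-E)f=\delta_o$. This gives $\gamma_o\le\|f\|^2$, which is
excluded by $E\in\cS$.
\end{proof}

We choose a distant site in two steps: first an auxiliary site $g$, and then, by
Bayes' rule, a site which could have chosen the same $g$. Put
$e_x=\psi_x^z/\|\psi_x^z\|$ and $q(x,g)=|e_x(g)|^2$, and, with $0/0=0$,
\[
Z_x(g)=\sum_y\psi_x(y)^2q(y,g),\qquad
\pi_z(x,y)=\psi_x(y)^2\sum_g\frac{q(x,g)\,q(y,g)}{Z_x(g)} .
\]

\begin{lemma}\label{lem:walk}
All $Z_x(g)$ are finite $\nu$-almost everywhere. For each covariant family of events
$\mathcal B_x$,
\begin{equation}\label{stat}
\int\sum_x\pi_z(o,x)\,1_{\mathcal B_x}\,d\nu=\nu(\mathcal B_o).
\end{equation}
For each fixed $x$, $\int\pi_{z}(o,x)\,d\nu\to0$ as $j\to\infty$.
\end{lemma}

\begin{proof}
For covariant $f\ge0$, apply \eqref{mtp} to $m(x,y)=\int f(x,y)\,d\nu_x$. By
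Lemma~\ref{lem:palm}(i),
\[
\int\sum_xf(o,x)\,d\nu=\int\sum_x\psi_o(x)^2f(x,o)\,d\nu .
\]
The choice $f=q$ shows that $Z_o(o)$ is integrable. So $Z_x(g)=\psi_x(g)^2Z_g(g)$ is
finite, and $\sum_x\pi_z(o,x)=1$. Lemma~\ref{lem:palm}(i) also gives
$\psi_o(x)^2\pi_z(x,o)=\pi_z(o,x)$. Hence the choice
$f(x,y)=\pi_z(x,y)1_{\mathcal B_y}$ yields \eqref{stat}.

Since $Z_o(g)\ge q(o,g)$,
\[
\Big|\frac{\pi_z(o,x)}{\psi_o(x)^2}-\frac{\pi_z(o,y)}{\psi_o(y)^2}\Big|
\le\sum_g|q(x,g)-q(y,g)| ,
\]
which tends to zero in measure by Lemma~\ref{lem:palm}(ii). For any finite $\Lambda$
we get $\pi_z(o,x)\le\psi_o(x)^2/\sum_{y\in\Lambda}\psi_o(y)^2+o(1)$. The last claim
now follows from Lemma~\ref{lem:palm}(iii) and $\pi_z\le1$.
\end{proof}

\subsection{Consequences of nonamenability}

Let $P=A/D$ and $\vartheta=\|P\|<1$. Let $X_k$ be simple random walk from $o$,
independent of $V$. The next estimate is a standard form of the spectral gap for
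functions of an iid field, cf.\ \cite{LN}.

\begin{lemma}\label{lem:gap}
One has $\E|\langle e_o,e_{X_k}\rangle|\le\vartheta^k$. For covariant families of
events $\mathcal E_x,\mathcal F_x$,
\[
\sum_xP^k(o,x)\,|\Cov(1_{\mathcal E_o},1_{\mathcal F_x})|\le\vartheta^k .
\]
\end{lemma}

\begin{proof}
Let $\alpha,\beta\ge0$ be covariant kernels whose rows have $\ell^2$ norm at most
one. By \eqref{mtp}, their columns have mean square norm at most one. By \eqref{mtp}
again,
\[
\E\sum_{y,g}P^k(o,y)\alpha(o,g)\beta(y,g)
=\E\sum_{x,y}P^k(x,y)\alpha(x,o)\beta(y,o)\le\vartheta^k .
\]
For the first claim take $\alpha(x,g)=\beta(x,g)=|e_x(g)|$. For the second, let
$1_{\mathcal E_x}=\sum_Sf_{x,S}$ be the orthogonal (Hoeffding) decomposition over
finite sets $S\subset\G$. Put $\alpha(x,g)^2=\sum_{S\ni g}\E[f_{x,S}^2]/|S|$, and
define $\beta$ likewise from $\mathcal F_x$. By Cauchy--Schwarz,
$|\Cov(1_{\mathcal E_o},1_{\mathcal F_y})|\le\sum_g\alpha(o,g)\beta(y,g)$.
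\end{proof}

Let $m_j$ be a median of $\|\psi_o^{z_j}\|$ under $\Pp$, and put
$N_x=N^j_x=\|\psi_x^{z_j}\|/m_j$.

\begin{lemma}\label{lem:tight}
The sequence $\log N_o^j$ is tight under $\Pp$. As $k\to\infty$,
$G_{z_j}(X_k,o)\to0$ in probability, uniformly in $j$. In particular
$G(X_k,o)\to0$ in probability.
\end{lemma}

\begin{proof}
Resample $V_x$. The resolvent identity gives
\[
\tilde G_z\delta_o-G_z\delta_o=(V_x-\tilde V_x)\,\tilde G_z(x,x)\,G_z(x,o)\,\psi^z_x .
\]
Take the inner product with $e_x=\tilde e_x$ to get
\begin{equation}\label{star}
|V_x-\tilde V_x|\,|\tilde G_z(x,x)|\,|G_z(x,o)|\,N_x
\le|G_z(o,o)|\,N_o\,|\langle e_o,e_x\rangle|
+|\tilde G_z(o,o)|\,\tilde N_o\,|\langle\tilde e_o,\tilde e_x\rangle| .
\end{equation}
By Lemma~\ref{lem:resample}, the right side divided by $N_o$ is bounded in
probability. For fixed $x$, the coefficient of $N_x$ has a nonzero limit as
$j\to\infty$. So $N_x/N_o$ is bounded in probability, and by the same argument so is
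$N_o/N_x$. Lemma~\ref{lem:gap} gives
\[
\tfrac12\,\Pp(N_o\ge L)\le\Pp(N_o\ge L,\ N_{X_k}\le1)+\vartheta^k
\le\Pp(N_o/N_{X_k}\ge L)+\vartheta^k .
\]
Taking first $k$ and then $L$ large makes this small uniformly in $j$. The event
$N_o\le1/L$ is treated in the same way, and tightness follows.

Now put $x=X_k$ in \eqref{star}. Apart from $G_z(x,o)$ and the two inner products,
each factor has a tight logarithm, uniformly in $j$ and $k$. The inner products have
mean at most $\vartheta^k$. This proves the second claim.
\end{proof}

We next select a second site $u$, through which the potential will be varied, and
construct the field $h$. From now on the notation \eqref{schur}--\eqref{w} refers to
$(x,y)=(o,u)$. Put $p=\frac12\Pp(\rho(\Sigma_o)>0)>0$.

\begin{lemma}\label{lem:u}
There is $K\ge1$ such that for every interval $I=[-M,M]$, $M\geq1$, and every
$\eps>0$ one can find a site $u\ne o$, a number $w_0>0$, a subsequence of $(z_j)$,
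and a covariant field $h_x=h_x(V_{\ne x})\in(0,\infty)$ with two properties. First,
\begin{equation}\label{cob}
h_o=|\psi_o(x)|\,h_x\qquad\text{for all $x$, $\nu$-almost everywhere.}
\end{equation}
Second, for each $z=z_j$ in the subsequence, $V_{F^c}$ satisfies all of the following
with probability at least $p^2/2$.
\begin{enumerate}[(a)]
\item The set $J=\{c\in I:w(c)\ge w_0\}$ has $|I\setminus J|\le\eps$.
\item $K^{-1}(|\alpha|+|\beta|)\le\|\alpha a^z+\beta b^z\|/m_j\le K(|\alpha|+|\beta|)$
for all $\alpha,\beta\in\C$.
\item $K^{-1}(1+|c|)\le h_o(V^c)\le K(1+|c|)$ for all $c\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eps_0=p^2/100$. By Lemma~\ref{lem:tight} we can choose $K$ so that
$3/K\le N_o^j\le K/3$ with probability at least $1-\eps_0$, for all $j$.

Given $M$ and $\eps$, let $\eps'>0$ be small. Let $\mathcal R$ be the set of $s\in\R$
such that $\{\rho=0\}$ fills at most a fraction $\eps'$ of each interval of center $s$
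and radius at most $r_0$. For small $r_0$ we have $\Pp(\Sigma_o\in\mathcal R)\ge p$.
Put $r_1=r_0/(M+1+8/\eps)$.

Average over $u=X_k$, with $k$ large. By Lemmas~\ref{lem:gap} and \ref{lem:tight}, for
each $j$ there is $u\ne o$ within distance $k$ of $o$ such that
$\Pp(\Sigma_o,\Sigma_u\in\mathcal R)\ge p^2-\eps_0$, and such that each of the
following two lines holds with probability at least $1-\eps_0$:
\begin{gather}
|\tau|\le r_1,\qquad|\psi_o(u)|\le1,\qquad|\psi_u(o)|\le1;\label{e1}\\
|\langle e_o,e_u\rangle|\le\tfrac12,\qquad|\psi^z_o(u)|\le\tfrac12,\qquad
|\psi^z_u(o)|\le\tfrac12 .\label{e2}
\end{gather}
Pass to a subsequence along which $u$ is constant.

\emph{Property (a).} Suppose that $\Sigma_o,\Sigma_u\in\mathcal R$ and that \eqref{e1}
holds. By \eqref{two}, $\sigma_o$ and $\sigma_u$ lie within $|\tau|$ of $\Sigma_o$ and
$\Sigma_u$. So $\rho(\sigma_o+\tau c)$ vanishes on a part of $I$ of measure at most
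$2\eps'(M+1)$. Changing variables to $1/c$, we see that $\rho(\sigma_u+\tau/c)$
vanishes on a part of $\{\eps/8\le|c|\le M\}$ of measure at most
$2\eps'M^2(1+8/\eps)$. For small $\eps'$, therefore, $|\{c\in I:w(c)=0\}|\le\eps/2$.
Hence (a) has probability at least $p^2-3\eps_0$ if $w_0$ is small.

\emph{Property (b).} Suppose that \eqref{e2} holds and that $N_o,N_u\in[3/K,K/3]$. Then
$\|\alpha\psi_o^z+\beta\psi_u^z\|/m_j$ lies between $3/(2K)$ and $K/3$ times
$|\alpha|+|\beta|$. Passing to the basis $a^z,b^z$ through \eqref{two} multiplies
$|\alpha|+|\beta|$ by a factor in $[\frac12,\frac32]$. So (b) fails with probability at
most $3\eps_0$.

\emph{The field $h$.} Pass to a subsequence along which the convergence in
Lemma~\ref{lem:palm}(ii) holds almost everywhere, for every $x$. By Koml\'os' theorem
\cite{Ko}, an $L^1$-bounded sequence has a subsequence all of whose further
subsequences are almost surely Ces\`aro convergent. After a diagonal extraction we may
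thus assume that, almost surely, the sets $\{j:N_o^j\le s\}$ for rational $s$, and the
set $\{j:\text{(b) holds}\}$, have densities relative to the subsequence. For every
potential, define
\[
h_x=\inf\big\{s>0:\ \{j:N_x^j\le s\}\text{ has upper density at least }\tfrac12\big\}.
\]
Tightness gives $0<h_x<\infty$ almost surely. Since $|\psi_o(x)|N_x^j/N_o^j\to1$
$\nu$-almost everywhere, \eqref{cob} holds. By Markov's inequality, outside an event of
probability $6\eps_0$ property (b) holds for a set of $j$ of density greater than
$\frac12$. This implies (c), by \eqref{two} and $c^z\to c$. Altogether (a)--(c) have
probability at least $p^2-12\eps_0\geq p^2/2$.
\end{proof}

\subsection{Stability of the choice of a distant site}

The next lemma is deterministic. It says that $\pi_z(o,\cdot)$ cannot avoid a family of
unfavorable events by adapting itself to the parameter $c$. A subscript $c$ indicates
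evaluation at $V^c$, and we abbreviate $\psi_o$ and $Z_o$ at $V^c$ by $\psi_c$ and $Z_c$.

\begin{lemma}\label{lem:stable}
There is $\delta_*=\delta_*(K,M,\eps)>0$ with the following property. Suppose that (a)
and (b) hold, that $\sup_{c\in I\setminus\{0\}}|c^z-c|\le\delta_*$, and that all $Z_c(g)$
are finite for almost every $c\in J$. If $B_x\subset J$ are Borel sets with
$|B_x|\ge5\eps$ for all $x\in\G$, then
\begin{equation}\label{stable}
\sum_x\int_{B_x}\pi_z(o,x;V^c)\,dc\ \ge\ \delta_* .
\end{equation}
\end{lemma}

\begin{proof}
The constants in $\gtrsim$ and $\lesssim$ depend only on $K,M,\eps$. Let $\Pi$ be the
span of $a^z$ and $b^z$, and put $v(g)=(|a^z(g)|^2+|b^z(g)|^2)/m_j^2$. By (b),
\begin{equation}\label{v}
\sum_gv(g)\ge K^{-2},\qquad
|\phi(g)|^2\le K^2v(g)\|\phi\|^2\quad\text{for }\phi\in\Pi .
\end{equation}
In what follows, sums over $g$ are restricted to $v(g)>0$.

\emph{Step 1: lower bounds which do not depend on $c$.}
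Let $Q(c)$ be $c$ times the determinant of the matrix inverted in \eqref{schur}. By
\eqref{hyp}, $Q(c)$ and $Q_x(c):=Q(c)G_z\delta_x$ are polynomials in $c$ of degree at
most two. Moreover $\dist(Q_x(c),\Pi)=|Q(c)|\,d_x$, where $d_x$ does not depend on $c$.
The function $c\mapsto\psi_c(x)$ is affine. With maxima taken over $c\in I$, put
\[
\bar\psi(x)=\max|\psi_c(x)|,\qquad
\bar q(x,g)=\frac{\max|Q_x(c)(g)|^2}{\max\|Q_x(c)\|^2},\qquad
\bar Z(g)=\sum_x\bar\psi(x)^2\,\bar q(x,g).
\]
For given $x$ and $g$, each of the bounds
\[
\psi_c(x)^2\gtrsim\bar\psi(x)^2,\qquad q_c(x,g)\gtrsim\bar q(x,g),\qquad
q_c(o,g)\gtrsim v(g)
\]
fails on a set of $c$ of measure at most $\eps/2$, by (P). For the third bound, apply (P)
to $a^z(g)+c\,b^z(g)$, and use (b) and the smallness of $\delta_*$.

Choose $Z_*(g)\in(0,\infty)$ with
\[
|\{c\in J:Z_c(g)>Z_*(g)\}|\le\eps\le|\{c\in J:Z_c(g)\ge Z_*(g)\}| ,
\]
and put $R(g)=Z_*(g)/v(g)$. For each pair $x,g$, the three bounds and
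$Z_c(g)\le Z_*(g)$ hold together on a subset of $B_x$ of measure at least $\eps$. So the
left side of \eqref{stable} is
\[
\gtrsim\ \mathfrak m:=\sum_g\bar Z(g)/R(g).
\]
It remains to show that $\mathfrak m\gtrsim1$.

\emph{Step 2: exceptional sites.}
Call $x$ exceptional if $d_x\max|Q|<\frac14\max\|Q_x\|$. Let $T$ be the sum of
$\bar\psi(x)^2$ over the exceptional sites. Choose $R_*\in(0,\infty)$ with
\[
\sum_{R(g)>R_*}v(g)\ \le\ \frac1{16K^2}\ \le\ \sum_{R(g)\ge R_*}v(g).
\]
For exceptional $x$, let $\phi$ be $Q_x/\|Q_x\|$ at a maximizer of $\|Q_x\|$. Then
$\bar q(x,g)\ge|\phi(g)|^2$ and $\dist(\phi,\Pi)\le\frac14$. By \eqref{v}, the part of
$\phi$ outside $\{g:v(g)>0,\ R(g)\le R_*\}$ has norm at most $\frac14+\frac14$. Therefore
$\sum_{R(g)\le R_*}\bar q(x,g)\ge\frac34$, and
\begin{equation}\label{exc}
\mathfrak m\ge\tfrac34\,T/R_* .
\end{equation}

\emph{Step 3: the other sites.}
Let $J'$ be the set of $c\in J$ at which the bound in (P) holds for $Q$, so that
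$|J\setminus J'|\le\eps/2$. If $c\in J'$ and $x$ is not exceptional, then
$\|Q_x(c)\|\ge|Q(c)|d_x\gtrsim\max\|Q_x\|$. Hence $q_c(x,g)\lesssim\bar q(x,g)$ for all
$g$. By the choice of $Z_*$,
\[
\frac\eps2\,Z_*(g)\le\int_{J'}Z_c(g)\,dc\ \lesssim\
\bar Z(g)+\sum_{x\text{ exceptional}}\bar\psi(x)^2\int_Iq_c(x,g)\,dc .
\]
Divide by $R(g)$ and sum over $\{g:R(g)\ge R_*\}$. Since $\sum_gq_c(x,g)\le1$, the result
is $1\lesssim\mathfrak m+T/R_*$. By \eqref{exc}, $\mathfrak m\gtrsim1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nosc}]
Take $K$ from Lemma~\ref{lem:u} and put $K_1=2K$. Apply Lemmas~\ref{lem:u} and
\ref{lem:stable} with $M=4K_1^2+1$ and $\eps=1/(12K_1^2)$.

We first note that for any real affine function $\ell(c)=\alpha+\beta c$, the condition
\begin{equation}\label{aff}
K_1^{-1}(1+|c|)\le|\ell(c)|\le K_1(1+|c|)
\end{equation}
fails on a subset of $I$ of measure at least $6\eps$. Suppose otherwise. Then \eqref{aff}
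holds somewhere in each of $[-1,-\frac12]$, $[\frac12,1]$ and $[M-1,M]$. The first two
points give $|\alpha|\le2K_1$ and $|\beta|\le4K_1$. The third gives $|\beta|\ge1/(2K_1)$.
So $\ell$ has a zero $c_*$ with $|c_*|\le M-1$. But then \eqref{aff} fails whenever
$|c-c_*|<1/(4K_1^2)=3\eps$, a contradiction.

Let $\hat h_x$ be the smallest conditional median of $h_x$, under $\Pp$, given the
potential on $\{y:0<\dist(x,y)\le r\}$. Let $\mathcal B_x$ be the event that
$h_x/\hat h_x\notin[\frac12,2]$. By martingale convergence, $\Pp(\mathcal B_o)\to0$ as
$r\to\infty$. This event depends only on $V_{\ne o}$, so we can fix $r$ with
\begin{equation}\label{small}
\nu(\mathcal B_o)<w_0\,\delta_*\,p^2/4 .
\end{equation}

Almost surely $c^{z_j}\to c$ uniformly on $I\setminus\{0\}$. So for large $j$, with
probability at least $p^2/4$, $V_{F^c}$ satisfies (c) and the hypotheses of
Lemma~\ref{lem:stable}, and \eqref{cob} holds at $V^c$ for almost every $c\in J$. Fix such
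a $V_{F^c}$. Put $B_x=J$ if $\dist(x,F)\le r$, and $B_x=\{c\in J:V^c\in\mathcal B_x\}$
otherwise. In the second case $\hat h_x$ does not depend on $c$, so
$\ell(c)=\hat h_x\psi_c(x)$ is affine. By \eqref{cob} and (c), it satisfies \eqref{aff} at
almost every $c\in J\setminus B_x$. Thus $|B_x|\ge5\eps$ for every $x$.

Integrate \eqref{stable} over $V_{F^c}$, and use \eqref{w} and \eqref{stat}. This gives
\[
w_0\,\delta_*\,p^2/4\ \le\ \nu(\mathcal B_o)
+\sum_{\dist(x,F)\le r}\int\pi_{z_j}(o,x)\,d\nu .
\]
The last sum tends to zero by Lemma~\ref{lem:walk}, which contradicts \eqref{small}. Hence
$n=0$ almost everywhere on $\cS$. The other assertions follow from
Proposition~\ref{prop:SW}.
\end{proof}

\section{Absolutely continuous spectrum at weak disorder}

\begin{theorem}\label{thm:weak}
Let $\G$ be any nonamenable unimodular transitive graph, as in Section~\ref{sec:nosc}.
\begin{enumerate}[(i)]
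\item Let $\rho$ be bounded, supported in $[0,W]$, and almost everywhere positive on some
interval $(W-\delta,W)$. Let $E_+=\|A\|+W$ be the upper edge of the spectrum, and assume
\begin{equation}\label{weak}
\E\log(E_+-V_o)<\log D .
\end{equation}
Then $\cA\cap(E_+-\eps,E_+)$ has positive measure for every $\eps>0$.
\item Let $I\subset(\|A\|,D)$ be a compact interval, and let
$\rho(v)=\lambda/[\pi(v^2+\lambda^2)]$. For all small $\lambda>0$, almost every point of
$I$ lies in $\cA$. Thus almost surely $I\subset\sigma(H)$, and the spectrum is purely
absolutely continuous there.
\end{enumerate}
\end{theorem}

By Jensen's inequality, \eqref{weak} holds if $W-\E V_o<D-\|A\|$. For the uniform
distribution it therefore suffices that $W<2(D-\|A\|)$. In this range there is no interval
of localization at the upper edge, a phenomenon discovered on trees in \cite{AW11}.

The lower bounds on tunneling use two devices found in \cite{BO} for the lattice
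$\{4,5\}$. One is to average $\log|G|$ over the energy. The other, for the Cauchy law, is
to compare the logarithmic cost of propagation over a finite block with an entropy. Let
\[
S_k=-\sum_xP^k(o,x)\log P^k(o,x),\qquad
U_k(z)=\sum_xP^k(o,x)\,\E\log|G_z(x,o)| .
\]
The limit $\mathfrak h=\lim S_k/k$ exists by subadditivity. For bounded $\rho$, the moments
$\E|G_z(x,y)|^{1/4}$ are bounded uniformly in $x,y,z$ \cite{AM}, \cite[Ch.~8]{AWb}. So
$U_k\le C$, and $\log^+|G_z(x,o)|$ is uniformly integrable. By Fatou's lemma, for almost
every $E$,
\begin{equation}\label{usc}
\limsup U_k(z)\le U_k(E)\qquad\text{as $z\to E$ nontangentially.}
\end{equation}

\begin{lemma}\label{lem:entropy}
Let $\rho$ be bounded. For almost every $E\notin\cA$ with $n(E)>0$,
\[
\limsup_{k\to\infty}U_k(E)/k\le-\mathfrak h .
\]
\end{lemma}

\begin{proof}
By Theorems~\ref{thm:nosc} and \ref{thm:l1}, we may assume \eqref{l1}. Choose a summable
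$t:\G\to(0,1]$ with $t\ge\min\{t_\eps,1\}$. Then
$\E\log|G(x,o)|\le(1-\eps)\log t(x)+C$. By Jensen's inequality,
$\sum_xP^k(o,x)\log t(x)\le-S_k+\log\sum_xt(x)$. Divide by $k$, and let $k\to\infty$ and
then $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
(i) Let $E_0>E_+$ and $L(E_0)=\E\log(E_0-V_o)$. Then $-G_{E_0}(x,o)$ is the sum, over all
walks from $o$ to $x$, of the product of the positive factors $(E_0-V_y)^{-1}$ along the
walk. Keep only the $D^kP^k(o,x)$ walks of length $k$, and apply the inequality of
arithmetic and geometric means. This gives
\begin{equation}\label{low}
U_k(E_0)\ge-S_k+k\log D-(k+1)L(E_0).
\end{equation}

Suppose that $\cA$ meets $I_\eps=(E_+-\eps,E_+)$ in a null set, where $\eps<\delta$. By
Lemma~\ref{lem:pos} in the appendix, $n>0$ almost everywhere on $I_\eps$. The function
$U_k$ is subharmonic and bounded above in the complement of $[-\|A\|,E_+]$ in the Riemann
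sphere, and $U_k(\bar z)=U_k(z)$. Let $\varpi_{E_0}$ be harmonic measure for this domain.
It is absolutely continuous. Mapping the domain to a disc and using \eqref{usc}, we get
$U_k(E_0)\le\int U_k(E)\,\varpi_{E_0}(dE)$. Lemma~\ref{lem:entropy}, Fatou's lemma and
\eqref{low} now give
\[
-\mathfrak h+\log D-L(E_0)\le-\mathfrak h\,\varpi_{E_0}(I_\eps).
\]
As $E_0\downarrow E_+$ one has $\varpi_{E_0}(I_\eps)\to1$, which contradicts \eqref{weak}.

(ii) Write $\Lambda(x,y)=\E\log|G_z(x,y)|$, with $\Im z>0$. As a function of one potential
value in the lower half-plane, $\log|G_z(x,y)|$ is subharmonic and at most $-\log\Im z$.
The Cauchy law is harmonic measure from $-i\lambda$. Apply this at each site for the
operator restricted to a ball, and let the ball exhaust $\G$. By Fatou's lemma,
\begin{equation}\label{lloyd}
\Lambda(x,y)\ge\log|(A-z-i\lambda)^{-1}(x,y)| .
\end{equation}

Next, by \eqref{rank1}, $G_z(x,x')=\ell(V_y)/(V_y-\Sigma_y^z)$, where $\ell$ is affine and
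$\ell(\Sigma_y^z)=\psi_y^z(x)\psi_y^z(x')$. The average over $V_y$ of
$\log|V_y-\Sigma^z_y|$ is $\log|\Sigma^z_y+i\lambda|$. That of $\log|\ell(V_y)|$ is
$\log\max_\pm|\ell(\pm i\lambda)|$. Linear interpolation gives
$\lambda|\ell(\Sigma_y^z)|\le|\Sigma_y^z+i\lambda|\max_\pm|\ell(\pm i\lambda)|$. Since
$G_z(x,y)=\psi^z_y(x)/(V_y-\Sigma^z_y)$, it follows that
\[
\Lambda(x,x')\ge\Lambda(x,y)+\Lambda(y,x')+\log\lambda .
\]
Hence $U_{mk}(z)\ge m\,(U_k(z)+\log\lambda)$ for all $m\geq1$, if $\lambda\le1$.

Let $E\in I$, $\zeta=E+i\lambda$ and $k=\lfloor\lambda^{-1/2}\rfloor$. Consider the series
$(\zeta-A)^{-1}(x,o)=\sum_lA^l(x,o)\zeta^{-l-1}$. The terms with $l+1\le E/\lambda$ have
real part at least half their modulus. The others sum to $O(e^{-c/\lambda})$, because
$\min I>\|A\|$. As $A^k(x,o)$ is an integer, for small $\lambda$ we get
\[
|(\zeta-A)^{-1}(x,o)|\ge\tfrac14\,D^kP^k(o,x)\,|\zeta|^{-k-1}.
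\]
With \eqref{lloyd} and \eqref{usc}, this gives for almost every $E\in I$ and all $m$
\[
\frac{U_{mk}(E)}{mk}\ \ge\ -\frac{S_k}k+\log D-\frac{k+1}k\log|\zeta|
+\frac{\log(\lambda/4)}k .
\]
As $\lambda\to0$, the right side tends to $-\mathfrak h+\log(D/E)>-\mathfrak h$, uniformly
on $I$. By Lemma~\ref{lem:pos}, $n>0$ almost everywhere. Lemma~\ref{lem:entropy} then shows
that almost every $E\in I$ lies in $\cA$.
\end{proof}

\section{Discussion: what the argument leaves open}

\noindent 1.~Theorem~\ref{thm:l1} controls the Green function outside events of small but
fixed probability. It does not see amplitudes which are large only on events of vanishing
probability. The criterion suggested in \cite[Section~4]{AW16}, in terms of
$\E\min\{|\tau|,1\}$, includes those contributions. It is not proved here.

\medskip
\noindent 2.~For bounded potentials, Theorem~\ref{thm:weak} gives a deterministic set of
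positive measure on which the spectrum is purely absolutely continuous. We do not show that
this set contains an interval. On trees it does \cite{Kl,AW11}. On the graphs of \cite{BO},
intervals are known for truncated Cauchy laws, and a count of geodesics gives an explicit
range of disorder different from \eqref{weak}.

\medskip
\noindent 3.~Nonamenability enters the proof of Theorem~\ref{thm:nosc} only through
Lemma~\ref{lem:gap}, but that use is essential to it. In particular, we do not determine
whether the continuous spectrum in Theorem~\ref{thm:long} is singular or absolutely
continuous.

\appendix
\section*{APPENDIX}
\section{Positivity of the density of states}

\begin{lemma}\label{lem:pos}
If $\rho>0$ almost everywhere on an open set $O$, then $n>0$ almost everywhere on
$\sigma(A)+O$.
\end{lemma}

\begin{proof}
Let $B=\{n=0\}$, so that $1_B(H)=0$ almost surely. Let $E=E_1+v$, with $E_1\in\sigma(A)$ and
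$[v-2\eps,v+2\eps]\subset O$. Take a unit vector $f$ with finite support $F$ and
$\|(A-E_1)f\|\le\eps$. Put $H_s=H+s1_F$. By Fubini's theorem there is a potential, with
$|V_x-v|\le\eps$ on $F$, for which $1_B(H_s)=0$ at almost every $s\in[-\eps,\eps]$. For
these $s$ we have $\|(H_s-E)f\|\le3\eps$. So the spectral measure $\mu^s$ of $f$ gives mass
at least $\frac34$ to $[E-6\eps,E+6\eps]\setminus B$.

The compression of $(H_s-z)^{-1}$ to $F$ has the form $(s+Y)^{-1}$ with $\Im Y<0$, and
$\int_\R\Im(s+Y)^{-1}ds=\pi$. Hence $\int_\R\mu^s\,ds$ is Lebesgue measure. It follows that
$|[E-6\eps,E+6\eps]\setminus B|\ge\frac32\eps$ for all small $\eps$. So no point of
$\sigma(A)+O$ is a density point of $B$.
\end{proof}

\end{document}
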